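# On the growth of Nichols algebras over finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite non-abelian simple group, outside a finite set of exceptions. We prove that in characteristic $0$ the Nichols algebra of a Yetter–Drinfeld module over $G$ grows exponentially, unless the module is supported at the identity. This classifies the Nichols algebras over $G$ with finite Gelfand–Kirillov dimension. It also shows that a pointed Hopf algebra with group $G$ and finite Gelfand–Kirillov dimension is the smash product of $G$ with a connected Hopf algebra. The proof rests on a criterion for exponential growth, valid over every group and every field, and on primitive elements that appear after reduction modulo a prime.

## 1. Introduction

### 1.1. Antecedents

Let $\Bbbk$ be an algebraically closed field of characteristic $0$ and $\Gamma$ a group. The classification of pointed Hopf algebras with finite Gelfand–Kirillov dimension (GKdim) begins with the following problem.

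**Question 1.1.** For which finite-dimensional Yetter–Drinfeld modules $V$ over $\Bbbk\Gamma$ is $\operatorname{GKdim}\mathcal B(V)$ finite?

Andruskiewitsch, Angiono and Heckenberger took it up for abelian groups in [AAH]. Their conjecture on diagonal type was proved in [AG]. Pale braidings are studied in [AAM], and nilpotent groups in [An].

For other groups, the literature mostly concerns the dimension of $\mathcal B(V)$ rather than its growth. Finite-dimensional Nichols algebras are classified in rank two in [HV], and over solvable groups in [HMV, AHV]. Those of the transpositions in $\mathbb S_n$, $n\ge6$, were recently shown to be infinite-dimensional [AAHLRV].

It is conjectured that a finite non-abelian simple group *collapses*, that is, it has no finite-dimensional Nichols algebra besides $\Bbbk$. See [AFGV] for alternating groups and [AC] for groups of Lie type, where the semisimple classes are the main obstacle. We know of no non-abelian simple group for which Question 1.1 had been answered.

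### 1.2. The main result

**Theorem 1.2.** *There is an integer $n_0$ with the following property. Let $G$ be a finite non-abelian simple group with $|G|>n_0$, and let $V$ be a finite-dimensional Yetter–Drinfeld module over $\Bbbk G$. If $\operatorname{supp}V\subseteq\{1\}$, then $\mathcal B(V)$ is the symmetric algebra of $V$. Otherwise $\mathcal B(V)$ has exponential growth.*

The first assertion is clear, because the braiding is then the flip. We do not compute $n_0$, so the theorem says nothing about the sporadic groups or any other particular group. The proof uses the classification of finite simple groups.

#### 1.2.1. Organization of the paper and scheme of the proof

Section 2 contains the criterion for exponential growth, Theorem 2.3. Section 3 gives ways to verify it, most of them after reduction modulo a prime. These two sections do not use the classification. The conjugacy classes are then treated as follows.

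| Group | Class | Source of growth | Where |
|---|---|---|---|
| Alternating | all | non-commuting conjugates; powers | §4 |
| Lie type | unipotent | a minimal parabolic subgroup; powers | §5.2 |
| Lie type | non-regular semisimple part $\ne1$ | a normalized unipotent subgroup | §5.3 |
| Lie type | regular semisimple | new primitive elements | §6 |

#### 1.2.2. About the proofs

Several techniques are borrowed.

- The Hopf algebra in Lemma 2.2 comes, for diagonal type, from [AAH2]; see also [AG].
- Reduction modulo $p$, the filtration by a normal $p$-subgroup, and the comparison of quadratic relations in two characteristics come from [HMV, AHV].
- Conjugate powers and juxtaposition of permutations are classical tools in the collapse problem [AFGV].
- Cubic relations were related to $\mathrm{PSL}_2(\mathbb Z)$ in [HLV]. Lemma 3.8 was suggested by the cohomological description of Nichols algebras in [KS].

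The main new ingredients are Theorem 2.3 and the use of triples with product $1$ in Lemma 3.8.

### 1.3. Applications

**Theorem 1.3.** *Let $\mathcal H$ be a pointed Hopf algebra over $\Bbbk$ whose group of group-likes $G$ is as in Theorem 1.2. The following are equivalent:*

(a) $\operatorname{GKdim}\mathcal H<\infty$.

(b) *$\mathcal H\simeq\mathcal H^\circ\#\Bbbk G$, where $\mathcal H^\circ$ is a connected Hopf algebra with finite GKdim on which $G$ acts.*

*In this case $\mathcal H$ is affine and noetherian, and its GKdim is an integer.*

*Proof.* Suppose that the infinitesimal braiding is not supported at $1$. Then $\operatorname{gr}\mathcal H$ has an affine subalgebra of exponential growth by Theorem 1.2, and hence so does $\mathcal H$.

Otherwise no two distinct group-likes are linked by a non-trivial skew-primitive element. By [Mo], the indecomposable component $\mathcal H^\circ$ of $1$ is connected and $\mathcal H=\mathcal H^\circ\#\Bbbk G$. Both algebras have the same GKdim. When it is finite, $\operatorname{gr}\mathcal H^\circ$ is a polynomial ring in that many variables [Zh], which gives the last claim. ∎

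In particular these groups collapse. The theorem also answers, for them, the question of noetherianity of pointed Hopf algebras with finite GKdim discussed in [AHV2].

## 2. Preliminaries

### 2.1. Conventions

In this section $\Gamma$ is any group and $\mathbb F$ is an algebraically closed field of any characteristic. A *YD module* is a finite-dimensional Yetter–Drinfeld module over $\mathbb F\Gamma$. Its braiding is $c(v\otimes w)=g\cdot w\otimes v$ for $v\in V_g$. We have $\mathcal B^n(V)=V^{\otimes n}/\ker S_n$, where $S_n$ is the quantum symmetrizer.

Put $d_V(n)=\dim\mathcal B^{\le n}(V)$. This function is submultiplicative, so $\lim d_V(n)^{1/n}$ exists. We call $V$ *exponential* if the limit is greater than $1$.

If $H\le\Gamma$, then an $H$-stable graded subspace of $V$ supported in $H$ is a YD module over $H$. Its Nichols algebra embeds in $\mathcal B(V)$.

Let $t$ be an element of degree $g$ in a homogeneous basis of $V$. Then $\operatorname{ad}t(u)=tu-(g\cdot u)t$. The skew derivation $\partial_t$ of $\mathcal B(V)$ sends $t$ to $1$, kills the other basis vectors, and satisfies
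$$\partial_t(ab)=\partial_t(a)(g\cdot b)+a\,\partial_t(b).$$

### 2.2. Comparison of growth

**Lemma 2.1.** (a) *If $W$ is the graded module associated to a filtration of $V$ by YD submodules, then $d_W\le d_V$.*

(b) *Let $R$ be a connected graded Hopf algebra in the Yetter–Drinfeld category, and let $W\subseteq R^{\le h}$ be a YD module of primitive elements. Then $d_W(n)\le\dim R^{\le hn}$.*

*Proof.* (a) The rank of $S_n$ is at least the rank of its associated graded map.

(b) Filter the subalgebra generated by $W$ by word length. The associated graded Hopf algebra is generated by $W$ in degree one, so it maps onto $\mathcal B(W)$. ∎

**Lemma 2.2.** *Let $V=U_*\oplus U_0\oplus U_1\oplus\dots\oplus U_k$. Give the summands integer weights $w_*=0$, $w_0<0$ and $w_1,\dots,w_k>0$. Let $W\subseteq\mathcal B(V)$ be the sum of $U_*$ and of some of the YD modules*
$$\operatorname{ad}U_{i_s}\cdots\operatorname{ad}U_{i_1}(U_0),\qquad 1\le i_j\le k,\quad w_{i_1}+\dots+w_{i_s}=-w_0,\quad s<h.$$
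*Then $d_W(n)\le d_V(hn)$.*

*Proof.* The Hopf algebra $\mathcal B=\mathcal B(V)$ is graded by weight. Let $\mathcal K$ be the space of those $b$ of weight $0$ for which all left tensorands of $\Delta(b)$ have weight $\ge0$. Let $\Delta_0(b)$ be the component of $\Delta(b)$ of weight $(0,0)$.

Since weights add, $\mathcal K$ is a subalgebra and $\Delta_0$ is multiplicative on it. Coassociativity of $\Delta$ shows that $\Delta_0$ maps $\mathcal K$ into $\mathcal K\otimes\mathcal K$ and is coassociative. So $\mathcal K$ is a connected graded Hopf algebra.

Let $\mathcal B'$ be the subalgebra generated by $U_1,\dots,U_k$. If $\Delta(u)-u\otimes1\in\mathcal B'\otimes\mathcal B$ and $t\in U_i$ with $1\le i\le k$, then direct expansion gives the same property for $\operatorname{ad}t(u)$. The elements of $\mathcal B'$ of weight $0$ are scalars. Hence $W$ lies in $\mathcal K$ and is primitive there. Apply Lemma 2.1(b). ∎

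Write $U*W=\operatorname{ad}U(W)\subseteq\mathcal B^2(U\oplus W)$. The symmetrizer identifies it with the image of $1-c^2$ on $U\otimes W$. By Lemma 2.2, *if $U*W$ is exponential, then so is $U\oplus W$.*

### 2.3. A criterion for exponential growth

A *marked family* is a finite family of non-zero YD modules $U_i$, each with a mark $\mu_i$ in a group $\Lambda$. We allow two kinds.

- **(N)** Here $\Lambda=\Gamma$ and $\mu_i\in\operatorname{supp}U_i$. Two elements of $\Lambda$ are *linked* if they do not commute.
- **(D)** Here $\Gamma$ is abelian, $\Lambda=\Gamma\times\widehat\Gamma$, and $U_i$ is one-dimensional with degree and character $\mu_i=(g_i,\chi_i)$. The pairs $(g,\chi)$ and $(h,\eta)$ are *linked* if $\chi(h)\eta(g)\ne1$.

In both cases, the elements not linked to a given one form a subgroup of $\Lambda$. From now on $K=512$.

**Theorem 2.3.** *If one member of a marked family is linked to $K$ other members, then $\bigoplus U_i$ is exponential.*

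*Proof.* **Step 1.** *If $U_0$ is linked to distinct other members $U_1,\dots,U_s$, then $\operatorname{ad}U_s\cdots\operatorname{ad}U_1(U_0)$ is non-zero and admits the mark $\mu_s\cdots\mu_1\mu_0$.*

Let $g_i\in\Gamma$ be the group element in $\mu_i$. Take a basis vector $t_i\in U_i$ of degree $g_i$, and write $\partial_i=\partial_{t_i}$. Set $u_0=t_0$, $u_k=\operatorname{ad}t_k(u_{k-1})$ and $b_k=\partial_0(u_k)$. Then
$$b_k=t_kb_{k-1}-\partial_0(g_k\cdot u_{k-1})\,(g_0\cdot t_k).$$
As $U_k$ does not occur in $u_{k-1}$, we get
$$\partial_k(b_k)=g_k\cdot b_{k-1}-\partial_0(g_k\cdot u_{k-1})\,\partial_k(g_0\cdot t_k).$$
In case (N) the last factor vanishes, since $g_0\cdot t_k$ does not have degree $g_k$. In case (D) the right side is $(1-\chi_0(g_k)\chi_k(g_0))\,g_k\cdot b_{k-1}$. Since $b_0=1$, induction gives $b_s\ne0$.

**Step 2.** *Suppose that $U_0$ is linked to $D\ge8s$ other members, and put $V=\bigoplus U_i$. Then there is a marked family with sum $W$ such that $d_W(n)\le d_V((s+2)n)$, and one of its members is linked to at least $(D/8s)^s$ others.*

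Fix a member $U_*$ linked to $U_0$, and let $C$ be the subgroup of elements not linked to $\mu_*$. Thus $\mu_0\notin C$. Among the other members linked to $U_0$, choose $U_1,\dots,U_{k+1}$ with $k\ge D/4$, so that their marks lie all inside $C$ or all outside $C$.

For $S=\{i_1<\dots<i_s\}\subseteq\{1,\dots,k\}$, put $\mu_S=\mu_{i_s}\cdots\mu_{i_1}\mu_0$. In the first case every $\mu_S$ lies outside $C$. In the second case at least one of $\mu_S$ and $\mu_{k+1}\mu_S$ does.

So one of these two choices lies outside $C$ for at least half of the sets $S$. By Step 1, these marks belong to non-zero iterated commutators, all of the same length and of pairwise different multidegrees. Take these commutators and $U_*$ as the new family. Lemma 2.2 applies with $w_1=\dots=w_{k+1}=1$ and $w_0=-s$ or $-s-1$. The number of members linked to $U_*$ is at least $\frac12\binom ks\ge(D/8s)^s$.

**Step 3.** Apply Step 2 repeatedly, with $s_n=2^{n+1}$ and $D_0=2^9$. The successive numbers of links satisfy
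$$\log_2D_{n+1}\ge s_n(\log_2D_n-n-4).$$
Put $P_n=s_0\cdots s_{n-1}$. Then $\sum_{n\ge0}(n+4)/P_n<8$. By induction, $\log_2D_n-n-4\ge P_n$ for all $n$; in particular Step 2 can always be applied. Also $\prod_{i<n}(s_i+2)\le5P_n$. Therefore $d_V(5P_n)\ge D_n\ge2^{P_n}$. ∎

**Corollary 2.4.** *Let $x_0,\dots,x_K\in\operatorname{supp}V$ be pairwise non-conjugate in a subgroup that contains them. If $x_0$ commutes with none of the others, then $V$ is exponential.* ∎

**Corollary 2.5.** *Let $\Gamma$ be a finite non-abelian simple group.*

(a) *If $V$ has five composition factors with support different from $\{1\}$, then $V$ is exponential.*

(b) *Let $1\ne x\in\operatorname{supp}U$. Then $U\oplus W$ is exponential in either of these cases:*

- *$W$ is supported at $1$ and has five non-trivial composition factors;*
- *$\operatorname{supp}W$ contains a class $Y$ with $|Y|\ge6|C_\Gamma(x)|$.*

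*Proof.* (a) We may replace $V$ by the direct sum of its composition factors. No two non-trivial classes of $\Gamma$ commute elementwise. If $x$ and $y$ do not commute, then $1-c^2$ is non-zero on $V_x\otimes V_y$, and $xy\ne1$.

Given $\lambda$ factors as in the statement, divide them into two groups of nearly equal size and apply $*$. This yields at least $\lfloor\lambda^2/4\rfloor$ such factors. Starting from $\lambda\ge5$ we eventually exceed $K$, and Theorem 2.3 applies.

(b) In the first case, $x$ acts non-trivially on each non-trivial factor $W_i$ of $W$. So $x\in\operatorname{supp}(W_i*U)$, and (a) applies.

In the second case, $\Gamma$ has at least five orbits on the non-commuting pairs in $x^\Gamma\times Y$. Each orbit spans a $c^2$-stable direct summand of $U\otimes W$. So (a) applies to $U*W$. ∎

## 3. Simple Yetter–Drinfeld modules and their reductions

### 3.1. The setting

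Let $G$ be a finite group and $V$ a simple YD module over $\Bbbk G$, supported on the class $X$ of $x$. Then $x$ acts on $V_x$ by a root of unity $\epsilon$, whose order we call $N$. On the parts of $G$-degree $z$ of $V^{\otimes2}$ and $V^{\otimes3}$, respectively, we have
$$c^2=\epsilon^{-2}z,\qquad (c_1c_2)^3=\epsilon^{-3}z.\tag{3.1}$$

The braiding permutes the spaces $V_x\otimes V_y$ according to $(x,y)\mapsto(xyx^{-1},x)$. The square of this map is conjugation by $z=xy$. Let $m=m(x,y)$ be the order of $z$ modulo the centre of $\langle x,y\rangle$. The orbit of $(x,y)$ has length $2m$ or $m$. The second possibility requires that $m=2k+1$ and that conjugation by $z^kx$ interchange $x$ and $y$.

**Lemma 3.1.** *$V$ is exponential in each of the following cases.*

(a) *$\epsilon^2\ne1$, and $x$ is conjugate to at least $2K+2$ of its powers.*

(b) *Some $y\in X$ is not conjugate to $x$ in $\langle x,y\rangle$, and $m(x,y)\ge K+3$.*

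(c) *A subgroup containing $x$ maps to $\mathrm{PGL}_2(q)$, with $q$ odd and $q\ge4K+13$. Its image contains $\mathrm{PSL}_2(q)$, and $x$ maps to an involution.*

*Proof.* (a) Let $B$ be the group of units $b$ modulo $|x|$ with $x^b\in X$. Lines in the spaces $V_{x^b}$ form a family of kind (D) over $\langle x\rangle$. The line of $x$ is linked to that of $x^b$ unless $\epsilon^{b+b^{-1}}=1$, that is, unless $b^2\equiv-1 \pmod N$. Such $b$ form at most one coset of a subgroup of $B$, and this coset does not contain $1$. So at least $K$ lines are linked to the line of $x$.

(b) Let $U$ and $W$ be the parts of $V$ over the classes of $x$ and $y$ in $\langle x,y\rangle$, and put $z=xy$. Then $z$ has at least $m$ eigenvalues on $(U\otimes W)_z$. By (3.1), it has at least $m-1$ distinct eigenvalues $\nu_i$ on $(U*W)_z$. The corresponding eigenlines are linked when $\nu_i\nu_j\ne1$. So each is linked to at least $m-3$ others.

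(c) Take a torus of $\mathrm{PGL}_2(q)$ whose order $q\mp1$ is divisible by $4$. Each class of involutions of $\mathrm{PGL}_2(q)$ is a single $\mathrm{PSL}_2(q)$-orbit and contains half of the reflections in the normalizer of this torus. Two of these reflections have a product of even order $(q\mp1)/2$. They are not conjugate in the dihedral group they generate. Lift them to conjugates of $x$ and apply (b). ∎

Now fix a prime $p$ and put $\mathbb F=\overline{\mathbb F}_p$. The module $V$ is defined over a cyclotomic field. Choose a graded $G$-stable lattice $V_{\mathcal O}$ over the local ring $\mathcal O$ of a prime above $p$. Let $\mathcal B_{\mathcal O}$ be the image of $T(V_{\mathcal O})$ in $\mathcal B(V)$, and set
$$\overline V=V_{\mathcal O}\otimes\mathbb F,\qquad\overline{\mathcal B}=\mathcal B_{\mathcal O}\otimes\mathbb F.$$
Then $\overline{\mathcal B}$ is a graded Hopf algebra with the same Hilbert series as $\mathcal B(V)$, and it maps onto $\mathcal B(\overline V)$. The lowest non-zero component of the kernel is primitive.

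We call the primitive elements of $\overline{\mathcal B}$ of degree at least $2$ *new*. By Lemma 2.1(b), *if a YD module of primitive elements of $\overline{\mathcal B}$ is exponential, then so is $V$.*

### 3.2. Normalized $p$-subgroups

**Lemma 3.2.** *Let $Q$ be a normal $p$-subgroup of $H\le G$, and let $x\in H$. There are YD modules $V_0$ and $T$ over $\mathbb F[H/Q]$ such that:*

(i) *the support of $V_0$ is the class of the image $\bar x$ of $x$;*

(ii) *$T$ is supported at $1$, and $\operatorname{codim}T^h=\log_p|Q:C_Q(h)|$ for every $p'$-element $h\in H$;*

(iii) *if $V_0\oplus T$ is exponential, then so is $V$.*

*Proof.* Let $V_H$ be the part of $\overline V$ over $x^H$, and put $A=\mathcal B(V_H)\#\mathbb FH$. Filter $A$ by the powers of the Hopf ideal generated by $\{g-1:g\in Q\}$. The associated graded Hopf algebra is bigraded, by the degree in $V_H$ and by the filtration degree. It has the form $R\#\mathbb F[H/Q]$ with $R$ connected.

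The component $R^{1,0}$ is the space of $Q$-coinvariants $V_0=H_0(Q,V_H)$. It is primitive, and it is non-zero by Nakayama's lemma. This gives (i).

Let $J$ be the nilpotent ideal of $\mathbb F_pH$ generated by the elements $g-1$, $g\in Q$. Put $Q_k=Q\cap(1+J^k)$. The map $g\mapsto g-1$ embeds $Q_k/Q_{k+1}$ in $J^k/J^{k+1}$, and its image is primitive in $R^{0,k}$. Let $T=\bigoplus_k(Q_k/Q_{k+1})\otimes\mathbb F$. Then (ii) follows from coprime action.

Finally, the part of $R$ of total degree at most $n$ has dimension at most $|H|\,d_V(n)$. So (iii) follows from Lemma 2.1(b). ∎

**Proposition 3.3.** *Suppose that $x$ normalizes a $p$-subgroup $Q$, and let $s$ be the $p'$-part of $x$. If $|Q:C_Q(s)|$ is at least $(4K)^K$ and is not a prime, then $V$ is exponential.*

*Proof.* Enlarging $Q$ by the $p$-part of $x$ does not change the index. So we may apply Lemma 3.2 with $H=Q\rtimes\langle s\rangle$. Choose an eigenvector $v\in V_0$ of $s$, with eigenvalue $\nu$. Choose independent eigenvectors $t_i\in T$ with eigenvalues $\alpha_i\ne1$; there are $\log_p|Q:C_Q(s)|$ of them. Each $t_i$ is linked to $v$. If $p\le4K$, there are at least $K$ of them and we are done.

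Let $p>4K$. We still have $t_1$ and $t_2$. They generate $\mathbb F[t_1,t_2]/(t_1^p,t_2^p)$, and
$$\partial_v\big((\operatorname{ad}t_1)^a(\operatorname{ad}t_2)^bv\big)=(1-\alpha_1)^a(1-\alpha_2)^b\,t_1^at_2^b.$$
Choose $e\in\{1,2\}$ with $\kappa=\alpha_1^e\alpha_2^{-1}\ne1$. The elements
$$u_j=(\operatorname{ad}t_1)^{ej}(\operatorname{ad}t_2)^{2K-j}v,\qquad0\le j\le2K,$$
are non-zero. Lemma 2.2 applies to them, with weights $1$, $e$ and $-2eK$ for $t_1$, $t_2$ and $v$.

The element $u_j$ has degree $s$ and eigenvalue $\nu_0\kappa^j$, where $\nu_0=\nu\alpha_2^{2K}$. It is linked to $u_0$ unless $\nu_0^2\kappa^j=1$, and this cannot happen for two consecutive values of $j$. Apply Theorem 2.3. ∎

**Proposition 3.4.** *In the situation of Lemma 3.2, suppose that every simple $\mathbb FC_{H/Q}(\bar x)$-module has dimension $1$. Let $\bar y$ be a conjugate of $\bar x$ that does not commute with it. Let $h\in H$ be a $p'$-element with image in $\langle\bar x,\bar y\rangle$. If $|Q:C_Q(h)|\ge p^{2K+2}$, then $V$ is exponential.*

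*Proof.* The fixed space of $h$ in $T$ contains that of $\langle\bar x,\bar y\rangle$. So $1-\bar x$ has rank at least $K+1$ on $T$. The component of $T*V_0$ of degree $\bar x$ is $(1-\bar x)T\otimes(V_0)_{\bar x}$. Hence $T*V_0$ has at least $K+1$ composition factors supported on the class of $\bar x$. Mark one of them by $\bar y$ and the others by $\bar x$, and apply Theorem 2.3. ∎

### 3.3. New primitive elements

**Lemma 3.5.** *If $N$ is composite, there is a prime $p$ that gives a new primitive element of $G$-degree $x^n$, for some $n$ with $n\mid N$ and $1<n<N$.*

*Proof.* Take $v\in(V_{\mathcal O})_x$ and a linear form $f:V_{\mathcal O}\to\mathcal O$, supported in degree $x$, with $f(v)=1$. Then $f^{\otimes n}\circ S_n=(n)^!_\epsilon\,f^{\otimes n}$. Whenever $(n)^!_\epsilon\ne0$, the form $f^{\otimes n}$ descends to $\mathcal B_{\mathcal O}$, so $v^n\ne0$ in $\overline{\mathcal B}$.

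Choose $p\mid N$. Let $n$ be the $p'$-part of $N$ if this is greater than $1$, and let $n=p$ otherwise. The quantum binomial formula shows that $v^n$ is primitive in $\overline{\mathcal B}$. ∎

**Lemma 3.6.** *If $G$ is non-abelian simple, $x\ne1$ and $\epsilon=1$, then $V$ is exponential.*

*Proof.* Choose $p\nmid|x|$. As in the previous proof, all the $v^{p^j}$ are non-zero and primitive in $\overline{\mathcal B}$. Their $G$-degrees are different from $1$. Apply Corollary 2.5(a). ∎

**Lemma 3.7.** *Let $N=p$ be an odd prime. Suppose that $y\in X$ and $z=xy$ satisfy the following: $p\nmid|z|$, and the orbit of $(x,y)$ has length $2|z|$. Then there is a new primitive element of $G$-degree $z$.*

*Proof.* The braiding permutes cyclically the $2|z|$ summands in this orbit. On their sum, $c^{2|z|}=\epsilon^{-2|z|}$ by (3.1). This scalar differs from $1$, but it reduces to $1$. So $1+c$ is invertible on this sum in characteristic $0$, and it is not invertible in characteristic $p$. ∎

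Call a triple $(x_1,x_2,x_3)\in X^3$ *good* if $x_1x_2x_3=1$ and none of the elements $x_i^j$, $j\in\{2,3,5\}$, is central in $\langle x_1,x_2,x_3\rangle$. The set of good triples is stable under $G$ and under the braid group $\mathbb B_3$. Let $M\subseteq V^{\otimes3}$ be the direct summand that it spans, and $\overline M$ its reduction.

**Lemma 3.8.** *Let $\epsilon=-1$ and $p=2$. The kernel of $\overline{\mathcal B}^3\to\mathcal B^3(\overline V)$ contains a subquotient of the $G$-module $\overline M$ of dimension at least $\dim M/42$.*

*Proof.* Put $\tau_i=-c_i$. Then
$$S_3=(1-\tau_2+\tau_1\tau_2)(1-\tau_1).$$
The group $\mathbb B_3$ is defined by the single relation $\tau_1\tau_2\tau_1=\tau_2\tau_1\tau_2$. Hence, over any field, $S_3u=0$ if and only if there is a $1$-cocycle $f$ of $\mathbb B_3$ with
$$f(\tau_1)=(1-\tau_1)u,\qquad f(\tau_2)=0.\tag{3.2}$$

For a good triple, $m(x_1,x_2)$ is the order of $x_3$ modulo the centre of $\langle x_1,x_2,x_3\rangle$, so it is not $1$, $2$, $3$ or $5$. Thus every $\tau_1$-orbit of good triples has length at least $7$. It follows that
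$$e:=\dim\overline M^{\tau_1}\le\dim M/7.$$

*Characteristic $0$.* The central element $(\tau_1\tau_2)^3$ acts on $M$ by $-1$, by (3.1). So $H^1(\mathbb B_3,M)=0$. If the cocycle (3.2) is the coboundary of $u'$, then $u'\in M^{\tau_2}$ and $u-u'\in M^{\tau_1}$. Since $\tau_1$ and $\tau_2$ are conjugate, $\dim\ker S_3|_M\le2e$.

*Characteristic $2$.* Now the centre acts trivially. So $\overline M$ is a module over $\mathrm{PSL}_2(\mathbb Z)=\langle a\rangle*\langle b\rangle$, where $a=\tau_1\tau_2$ and $b=\tau_1\tau_2\tau_1$. The element $a$ rotates good triples and fixes none of them.

A cocycle of this group is an arbitrary choice of $f(a)\in\ker(1+a+a^2)$ and $f(b)\in\ker(1+b)$. These kernels have dimension $\frac23\dim M$ and at least $\frac12\dim M$. So the cocycles with $f(\tau_2)=0$ form a space of dimension at least $\frac16\dim M$.

Such a cocycle is determined by $f(\tau_1)$. Since $\tau_1=b\tau_2b^{-1}$, we have $f(\tau_1)=(1-\tau_1)f(b)$, so it has the form (3.2). Therefore $\dim\ker S_3|_{\overline M}\ge\frac16\dim M+e$.

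The two kernels differ in dimension by at least $\frac16\dim M-e\ge\dim M/42$. The quotient of the second by the reduction of the first is the required module. ∎

### 3.4. Conventions for the proof of Theorem 1.2

Suppose that Theorem 1.2 is false. Yetter–Drinfeld modules over $\Bbbk G$ are semisimple. So there is a sequence of pairs $(G,V)$ with $|G|\to\infty$, where $V$ is simple, $x\ne1$, and $V$ is not exponential. By Lemma 3.6, $\epsilon\ne1$.

We pass to subsequences freely. The words *large* and *bounded*, and the symbols $o$ and $O$, refer to this sequence. By the classification, we may assume that all the groups are alternating, or that all are of Lie type. In each case we show that $V$ is eventually exponential.

## 4. Alternating groups

Let $G=\mathbb A_n$. The class of $x$ is a full $\mathbb S_n$-class if $x$ has a cycle of even length, or two cycles of the same length.

**Case 1.** *The cycles of $x$ have bounded length, and at least two are non-trivial.*

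Some length $k$ occurs a large number of times. Write $x=x_1x_2$ according to a partition $\Omega_1\sqcup\Omega_2$ of the letters into $x$-stable sets. Here $\Omega_1$ consists of one non-trivial cycle and five cycles of length $k$, and $x_2\ne1$. As $|\Omega_1|\ge5$, the element $x_1$ has a conjugate $y_1$ in $\mathbb S(\Omega_1)$ that does not commute with it.

The element $x_2$ has $K+1$ distinct, pairwise commuting conjugates $a_0,\dots,a_K$ in $\mathbb S(\Omega_2)$:

- if $k\ge3$, invert one of the $k$-cycles;
- if $k=2$, replace $(a\,b)(c\,d)$ by $(a\,c)(b\,d)$ on one of many disjoint quadruples;
- if $k=1$, move a non-trivial cycle to one of many disjoint sets of fixed points.

Corollary 2.4 applies to $y_1a_0,x_1a_1,\dots,x_1a_K$. This argument uses only the support, and it works in every characteristic.

**Case 2.** *$x$ is a single cycle of bounded length $k$.*

Then $k$ and $N$ are odd. If $N$ is composite, Lemma 3.5 gives a new primitive element whose degree has at least two non-trivial cycles.

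Let $N$ be prime and $x=(1\,2\cdots k)$. Put $y=(1\,2\,4)$ if $k=3$, and $y=(1\,3)x^{-1}(1\,3)$ if $k\ge5$. Then $xy=(1\,3)(2\,4)$, and this does not commute with $x$. So Lemma 3.7 gives a new primitive element of degree $(1\,3)(2\,4)$.

In both situations, apply Case 1 to the YD module generated by the new element.

**Case 3.** *$x$ has a cycle $\gamma$ of large length $m$.*

The element $x$ is conjugate in $\mathbb A_n$ to $x^{a^2}$ for every $a$ prime to $|x|$. These powers are large in number. By Lemma 3.1(a), we may assume $\epsilon=-1$, so that $x$ has even order. Identify the support of $\gamma$ with $\mathbb Z/m$ so that $\gamma(t)=t+1$.

*Suppose $m$ is a power of $2$.* The maps $t\mapsto(1+4j)t+1$ are $m$-cycles. They have different multipliers, so they are pairwise non-conjugate in the affine group. Only $\gamma$ itself commutes with $\gamma$. Apply Corollary 2.4.

*Suppose $m$ is even and not a power of $2$.* Then $x$ normalizes the group $Q$ of even products of the transpositions $(t,\,t+m/2)$. The odd part $s$ of $x$ permutes these transpositions in orbits of length at least $3$. So $|Q:C_Q(s)|\ge2^{m/3}$, and Proposition 3.3 applies.

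*Suppose $m$ is odd.* Write $x=\gamma x_1$, where $x_1$ is an even permutation of even order of the remaining letters. If there are at least five such letters, choose a conjugate $y_1$ of $x_1$ that does not commute with it. Apply Corollary 2.4 to $\gamma y_1$ and the elements $\gamma^ax_1$, for units $a\ne1$.

Otherwise $x_1$ lies in the Klein group $E$ on four letters, and $C_G(x)=\langle\gamma\rangle\times E$. This group acts on $V_x$ by a character $\rho$ with $\rho(x_1)=-1$. Let $x_1'$ and $x_1''$ be the other involutions of $E$. For each square unit $a$ modulo $m$, consider $V_{\gamma^ax_1'}$. The scalar that decides whether it is linked to $V_x$ is
$$\rho(\gamma^ax_1')\,\rho(\gamma^{a^{-1}}x_1'')=-\rho(\gamma)^{a+a^{-1}}.$$
This is never $1$, since $\rho(\gamma)$ has odd order. Apply Theorem 2.3.

## 5. Groups of Lie type: non-regular classes

### 5.1. The setting

Write $G=\mathbf G^F/Z$. Here $\mathbf G$ is simple and simply connected, of rank $r$ and characteristic $\ell$, with root system $\Phi$, and $F$ is a Steinberg map. Let $q=\ell^f$ be the absolute value of the eigenvalues of $F$ on the character lattice. For Suzuki and Ree groups $f$ is a half-integer.

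Either $r$ is large and $G$ is classical, or $\Phi$ is fixed and $q$ is large. We use the following standard facts; see [MT, GLS].

- An $F$-stable connected unipotent group of dimension $d$ has $q^d$ rational points.
- A non-central class of $\mathbf G$ has dimension at least $2r$.
- For bounded rank, $|G|\asymp q^{\dim\mathbf G}$ and $|C_G(y)|=O(q^{\dim C_{\mathbf G}(y)})$. Moreover $G$ has $O(q^r)$ classes, and $G$ and the centralizers of its semisimple elements have a bounded number of unipotent classes.

Let $x=su$ be the Jordan decomposition. We use the same letters for lifts to $\mathbf G^F$.

### 5.2. Unipotent classes

**Case 1.** *$r$ and $f$ are bounded.*

Then $\ell$ is large, and $\epsilon^2\ne1$ because $N$ is a power of $\ell$. The powers $x^a$, $0<a<\ell$, fall into a bounded number of classes. So $x$ is conjugate to a large number of its powers, and Lemma 3.1(a) applies.

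**Case 2.** *$G$ has relative rank at least $2$, and $r$ or $f$ is large.*

Let $U$ be a Sylow $\ell$-subgroup. The set $X\cap U$ cannot lie in $O_\ell(P)$ for every minimal parabolic subgroup $P\supsetneq N_G(U)$. Otherwise all these $P$, and hence $G$, would normalize it. So we may assume that $x\in U\setminus Q$, where $Q=O_\ell(P)$ and $P=QL$ is such a parabolic subgroup.

The Levi factor $L$ has relative rank one, so its distinct Sylow $\ell$-subgroups intersect trivially. Hence $C_L(\bar x)$ lies in a Borel subgroup of $L$, and its simple modules in characteristic $\ell$ have dimension $1$.

Take a conjugate $\bar y$ of $\bar x$ in another Sylow subgroup. Then $\langle\bar x,\bar y\rangle$ is not an $\ell$-group. So it is non-abelian, and it contains an $\ell'$-element $h\ne1$.

Work with a maximal torus of the algebraic Levi subgroup that contains $h$. At least $2r$ roots are non-trivial on $h$, and the Levi subgroup has at most $8$ roots. Also, the roots outside the Levi subgroup generate the root lattice. Therefore $|Q:C_Q(h)|=q^d$ with $d\ge\max(1,r-4)$. Since $fd$ is large, Proposition 3.4 applies.

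**Case 3.** *$G$ has relative rank $1$ and $f$ is large.*

Then $G$ is $\mathrm{PSL}_2(k)$, $\mathrm{PSU}_3(k)$, ${}^2B_2(k)$ or ${}^2G_2(k)$, with $k$ large. Let $x\in U$ as before.

Suppose first that $U$ is non-abelian and $x\notin U'=[U,U]$. The conjugates of $x$ under a torus normalizing $U$ meet at least $(k^2-1)/3$ cosets of $U'$ in the unitary case. They meet $k-1$ cosets in the Suzuki and Ree cases. The centralizer $C_U(x)$ meets at most $k$, $2$ and $3$ cosets, respectively. So Corollary 2.4 applies inside $U$.

Otherwise $x$ is conjugate to the element $1$ of a subgroup $E\simeq(\mathbb F_k,+)$, whose normalizer induces all multiplications by non-zero squares. Here $E$ is $Z(U)$ or, in a Ree group, possibly the centralizer in $U$ of an involution.

Choose an $E$-eigenvector in $V_x$, with character $\psi$. This character is non-trivial, because $\psi(1)=\epsilon$. The translates of the eigenvector form a family of kind (D). The translate of degree $b^2$ is linked to the original one when $\psi(b^2+b^{-2})\ne1$. Weil's bound gives
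$$\Big|\sum_{b\ne0}\psi(b^2+b^{-2})\Big|\le4\sqrt k.$$
So this happens for a large number of $b$, and Theorem 2.3 applies.

### 5.3. Non-regular semisimple part

Assume that $s\ne1$ and that $\mathbf C=C_{\mathbf G}(s)$ is not a torus. Choose an $F$-stable Borel subgroup of $\mathbf C$ containing $u$, and an $F$-stable maximal torus in it. Let $\Phi_s\ne\emptyset$ be the set of roots of $\mathbf C$.

Choose $\lambda$ in the real span of the coroots of $\Phi_s$, strictly dominant for $\Phi_s$ and fixed by $q^{-1}F$. The root subgroups with $\langle\alpha,\lambda\rangle>0$ generate an $F$-stable unipotent group. Its group of rational points $Q$ contains $u$ and is normalized by $s$. We have
$$|Q:C_Q(s)|=q^{|R|/2},\qquad R=\Phi\setminus(\Phi_s\cup\Phi_0),\qquad\Phi_0=\{\alpha:\langle\alpha,\lambda\rangle=0\}.$$

**Lemma 5.1.** *$R$ is non-empty, and $|R|\ge r-4$ when $\Phi$ is classical. If $R=\{\pm\gamma\}$, then $\gamma(s)=-1$.*

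*Proof.* The span of $\Phi\setminus\Phi_s$ is stable under the Weyl group, so it is the whole space. Hence there is some $\gamma\in R$.

Let $\Phi$ be classical, in standard coordinates, and let $\pm e_i$ occur in $\gamma$. For at least $r-2$ indices $k$ we can write $\gamma=\beta_k+\beta'_k$, where $\beta_k=\pm e_i-e_k$ and $\beta_k'$ are roots. If neither summand lies in $R$, then one lies in $\Phi_s$ and the other in $\Phi_0$.

Suppose that this happened in the same order for two indices $k$ and $l$. Then the root $\beta_k-\beta_l=\beta_l'-\beta_k'$ would lie in $\Phi_s\cap\Phi_0$, which is empty. So all but two of the indices contribute an element of $R$.

Finally, $\langle\,\cdot\,,\lambda\rangle$ sums to zero over the orbit of $\gamma$ under the Weyl group of $\Phi_s$. All roots in this orbit take the same value at $s$. If $R=\{\pm\gamma\}$, the orbit must contain $-\gamma$, so $\gamma(s)=\gamma(s)^{-1}$. ∎

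Thus $|Q:C_Q(s)|$ is large. Proposition 3.3 applies unless this index is prime. In that case $R=\{\pm\gamma\}$, $q=\ell$ is large, and $r$ is bounded.

*If $u=1$,* then $x$ normalizes the group of type $A_1$ attached to the $F$-stable root $\gamma$. It acts on this group as an involution of $\mathrm{PGL}_2(\ell)$. Apply Lemma 3.1(c).

*If $u\ne1$,* then $u$ is conjugate in $C_G(s)$ to $u^a$ for a large number of $a$ with $1<a<\ell$. The elements $x$ and $su^a$ are pairwise non-conjugate in $Q\langle s\rangle$. Indeed, a conjugating element would lie in $C_Q(s)\langle s\rangle$, so it would act on $\langle u\rangle$ with $\ell$-power order.

Take $g\in Q\setminus C_Q(s)$. Then $s$ and $gsg^{-1}$ do not commute, since otherwise their quotient would be a non-trivial $\ell'$-element of $Q$. So $x$ commutes with none of the elements $g\,su^ag^{-1}$. Apply Corollary 2.4.

## 6. Groups of Lie type: regular semisimple classes

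### 6.1. The setting

Now $C_{\mathbf G}(x)$ is a torus. So $C=C_G(x)$ has order prime to $\ell$ and at most $(q+1)^r$. In particular $|X|/\sqrt{|G|}\to\infty$.

If $x$ is an involution, then every root takes the value $-1$ on it. This forces $G=\mathrm{PSL}_2(q)$ with $q$ odd, and Lemma 3.1(c) applies. So we assume $x^2\ne1$.

We need four known results.

- **(F1)** [LS2] If $G\ne\mathrm{PSL}_2(q)$ and $t>2/3$, then $\sum_{1\ne\chi\in\operatorname{Irr}G}\chi(1)^{-t}\to0$.
- **(F2)** [GLT], in the form of [MP, Lemma 6.1]. There is $\delta>0$ such that, in a simple classical group, $|C_G(g)|\le|G|^\delta$ implies $|\chi(g)|\le\chi(1)^{1/10}$ for all $\chi\in\operatorname{Irr}G$.
- **(F3)** [LS1, Lemma 3.4]. In classical groups of large rank, every non-trivial class has at least $q^{(2-o(1))r}$ elements.
- **(F4)** [BPS] For bounded rank, the proportion of elements of order prime to $p$ is bounded below by a positive constant independent of $p$ and $q$.

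We claim that eventually
$$|\chi(x)|\le\chi(1)^{1/10}\qquad\text{for all }\chi\in\operatorname{Irr}G.\tag{6.1}$$
For large rank this is (F2). For bounded rank, let $\mathbf T=C_{\mathbf G}(x)$. Then $\chi(x)=\sum_\theta\theta(x)\langle\chi,R_{\mathbf T}^\theta\rangle$ by [DL, (7.6.2)]. By [DL, §6], both the number of non-zero terms and their sizes are bounded in terms of the Weyl group. The least non-trivial character degree is large, so (6.1) follows.

Let $G\ne\mathrm{PSL}_2(q)$, and let $z$ also satisfy the bound (6.1). Frobenius' formula and (F1), with $t=7/10$, give
$$\#\{(x_1,x_2)\in X^2:x_1x_2=z\}=(1+o(1))\,|X|^2/|G|.\tag{6.2}$$

### 6.2. Counting

**Lemma 6.1.** *Eventually every class $Y\ne\{1\}$ satisfies $|Y|\ge6|C|$.*

*Proof.* We have $|C|\le(q+1)^r\le q^{1.6r}$. Use (F3) for large rank, and $q^{2r}=O(|Y|)$ for bounded rank. ∎

**Lemma 6.2.** *If $r\ge2$ is bounded, then $|X\cap C_G(g)|=o(|X|/|C|)$, uniformly in $g\ne1$.*

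*Proof.* Let $Y$ be the class of $g$. Then $|X\cap C_G(g)|/|X|=|Y\cap C|/|Y|$. So we may assume that $g$ is semisimple, and we must show that $|Y\cap C|\,|C|=o(|Y|)$. This is clear if the class of $g$ in $\mathbf G$ has dimension greater than $2r$.

Inspection of root subsystems shows that dimension $2r$ occurs in only two cases. These are pseudo-reflections in type $A_r$, and reflections, up to sign, in type $B_r$ with $q$ odd.

In type $A_r$, an element of $Y\cap C$ is determined, up to boundedly many choices, by an $x$-invariant line and hyperplane. As $x$ has distinct eigenvalues, there are $O(1)$ such elements. In type $B_r$ it is determined by an $x$-invariant line. The eigenspaces of $x$ have dimension at most $2$, so there are $O(q)$ such lines. In both cases $|Y\cap C|\,|C|=O(q^{r+1})=o(q^{2r})$. ∎

**Lemma 6.3.** *If $x$ has even order, then eventually there is a good triple.*

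*Proof.* Note that $x^j\ne1$ for $j=2,3,5$.

Let $G\ne\mathrm{PSL}_2(q)$. By (6.2), there are $(1+o(1))|X|^2/|C|$ triples in $X^3$ with product $1$. The number of those that are not good is at most $9|X|\max_j|X\cap C_G(x^j)|$.

For bounded rank this is negligible by Lemma 6.2. For large rank, the eigenvalues of $x^j$ on the natural module have multiplicity at most $10$. So $|C_G(x^j)|=|G|^{o(1)}$, and the number is again negligible.

Let $G=\mathrm{PSL}_2(q)$. Lift $x$ to a matrix of trace $t$; then $t\ne\pm1,\pm2$. By [Ma], there are three matrices of trace $t$ in $\mathrm{SL}_2(q)$ with product $1$. Their images lie in $X$.

The commutator of the first two has trace $2-(t+1)(t-2)^2\ne2$. As they are not involutions in $G$, they do not commute in $G$. The centralizer of a non-trivial power of $x$ is cyclic or dihedral, and in such a group the elements of order greater than $2$ commute. So the triple is good. ∎

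**Lemma 6.4.** *Let $G\ne\mathrm{PSL}_2(q)$ and let $p$ be an odd prime. Eventually there is $y\in X$ such that $z=xy\ne1$ has order prime to $p$ and the orbit of $(x,y)$ has length $2|z|$.*

*Proof.* *Large rank.* Fix a power of two $m>2/\delta$. Choose $z\in G$ of order $m$ for which the natural module is the sum of a free $\langle z\rangle$-module and a trivial module of bounded dimension. For this one can take a permutation matrix in a Levi subgroup of type $A$. Then
$$|C_G(z)|=|G|^{1/m+o(1)},\qquad|C_G(z^{m/2})|=|G|^{1/2+o(1)}.$$
By (F2) and (6.2), there are $|G|^{1-o(1)}$ pairs in $X^2$ with product $z$. So one of them has its first entry outside $C_G(z^{m/2})$. For this pair $m(x_1,x_2)=m$ is even, and the orbit has length $2m$.

*Bounded rank.* Choose $x_1,x_2\in X$ at random, and let $\pi$ be the distribution of $x_1x_2$. By (6.1) and (F1),
$$|G|\sum_z\big(\pi(z)-|G|^{-1}\big)^2=\sum_{\chi\ne1}\frac{|\chi(x)|^4}{\chi(1)^2}\longrightarrow0.$$
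By (F4), for a proportion of the $y\in X$ bounded away from $0$, the product $xy$ is non-trivial and has order prime to $p$.

By Lemma 6.2, $C\cap C_G(y)=1$ for all but $o(|X|)$ elements $y$. For such $y$ we have $m(x,y)=|xy|$. If the orbit has odd length, then some element interchanges $x$ and $y$. Its square lies in $C\cap C_G(y)$, so it is an involution.

The number of involutions is at most $\sum_\chi\chi(1)=O(q^{(\dim\mathbf G+r)/2})$. This is $o(|X|)$, because $\dim\mathbf G>3r$. So a suitable $y$ remains. ∎

### 6.3. End of the proof of Theorem 1.2

All primes $p$ used below divide $N$, so $p\ne\ell$. Two observations will finish each case.

**(A)** *If there is a new primitive element of $G$-degree different from $1$, then $V$ is exponential.* This follows from Lemma 6.1 and Corollary 2.5(b).

**(B)** *Let $M\ne0$ be the summand of $V^{\otimes n}$ spanned by a $G$-stable set of tuples with product $1$. If the new primitive elements include a subquotient $W$ of $\overline M$ with $\dim W\ge\dim M/42$, then $V$ is exponential.*

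To prove (B), let $U$ be a Sylow $\ell$-subgroup of $G$. It acts freely on $X$, because $|C|$ is prime to $\ell$. Taking $U$-invariants is exact in characteristic $p$. So $W$ has at most $\dim M/|U|$ trivial composition factors.

Every simple $\mathbb FG$-module has dimension at most $\sqrt{|G|}$, and $\dim M\ge|X|$. Hence $W$ has at least
$$\Big(\frac1{42}-\frac1{|U|}\Big)\frac{|X|}{\sqrt{|G|}}$$
non-trivial composition factors. This number is large, and Corollary 2.5(b) applies.

**Case 1.** *$N$ is composite.* The element $x^n$ in Lemma 3.5 is non-trivial, because $\epsilon^n\ne1$. Apply (A).

**Case 2.** *$N=p$ is an odd prime.* If $G\ne\mathrm{PSL}_2(q)$, combine Lemmas 6.4 and 3.7 with (A).

If $G=\mathrm{PSL}_2(q)$, then $x^{-1}\in X$. Let $M$ be the part of $V^{\otimes2}$ of $G$-degree $1$. There $c^2=\epsilon^{-2}$, and $c$ interchanges the distinct summands $V_y\otimes V_{y^{-1}}$ and $V_{y^{-1}}\otimes V_y$. So $1+c$ is invertible on $M$, while its kernel on $\overline M$ has dimension $\frac12\dim M$. Apply (B).

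**Case 3.** *$N=2$.* Take $p=2$. On the part of $V^{\otimes2}$ of $G$-degree $1$, the braiding is an involution that fixes no summand, because $x^2\ne1$. So $1+c$ has the same rank there in both characteristics.

Therefore, if $\overline{\mathcal B}^2\to\mathcal B^2(\overline V)$ is not injective, then (A) applies. If it is injective, then the module in Lemma 3.8 is primitive. Its ambient space $M$ is non-zero by Lemma 6.3, so (B) applies.

In every case $V$ is eventually exponential. This contradicts the choice made in §3.4 and proves Theorem 1.2. ∎
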